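\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{define}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathcal T}
\newcommand{\p}{\partial}

\begin{document}
\title{Global regularity for the 2D MHD equations with horizontal dissipation and horizontal magnetic diffusion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract}. We prove that the 2D incompressible MHD equations with equal viscosity and resistivity, both acting only in the horizontal direction, have a unique global solution for every initial datum in $H^1(\R^2)$. Smooth data give smooth solutions, and no smallness is assumed. The main estimate bounds the supremum of the velocity and of the magnetic field, on any finite time interval, in terms of the $L^2$ and $L^\infty$ norms of the data alone.

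\vspace{.2in}\noindent AMS (MOS) Numbers: 35Q35, 35B65, 76D03, 76W05

\vspace{.1in}\noindent Keywords: 2D MHD equations, horizontal dissipation, global regularity, Besov spaces.

\section{Introduction}

This paper concerns the 2D magnetohydrodynamic (MHD) equations
\begin{equation}\label{mhd}
\begin{cases}
\p_t u+u\cdot\nabla u+\nabla p=\nu\,\p_1^2u+b\cdot\nabla b,\\
\p_t b+u\cdot\nabla b=\nu\,\p_1^2b+b\cdot\nabla u,\\
\nabla\cdot u=\nabla\cdot b=0,
\end{cases}
\qquad x\in\R^2,\ t>0.
\end{equation}
Here $u$ is the velocity, $b$ the magnetic field, $p$ the total pressure and $\nu>0$. After a rescaling of time and amplitude we may take $\nu=1$. The Els\"asser fields $z^\pm=u\pm b$ then satisfy
\begin{equation}\label{els}
\p_t z^\pm+z^\mp\cdot\nabla z^\pm+\nabla p=\p_1^2z^\pm,\qquad \nabla\cdot z^\pm=0 .
\end{equation}
Nothing in these equations smooths in the vertical direction.

The basic question for a partially dissipative MHD system is whether large smooth data give global smooth solutions. With a full Laplacian in both equations they do \cite{ST}. Cao and Wu \cite{CW1} showed that one direction of dissipation in each equation is enough, provided that the two directions are different. Further combinations are treated in \cite{DZ}, and \cite{Wu} surveys the subject. The case (\ref{mhd}), in which the directions coincide, was taken up by Cao, Regmi and Wu \cite{CRW}, whose paper is the closest earlier work. They bounded the horizontal components $(u_1,b_1)$ in every $L^{2r}$, with growth of order $\sqrt{r\log r}$. They showed that a solution stays regular as long as these components lie in $L^2_tL^\infty_x$, and they obtained global regularity for a slightly regularized system. Paicu and Zhu \cite{PZ} constructed global solutions for small data on $\mathbb T\times\R$. The analogous Boussinesq problem was solved in \cite{CW2} and, for rougher data, in \cite{LT}. For (\ref{mhd}) with large data, both the $L^\infty$ bound and global regularity have, to our knowledge, remained open.

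We prove both. The system (\ref{mhd}) is globally well posed in $H^1$, and it propagates higher regularity. Moreover, $\|(u,b)(t)\|_{L^\infty}$ is bounded in terms of $t$ and the $L^2\cap L^\infty$ norm of the data, with no reference to derivatives.

The high-frequency estimates in the proof resemble the argument of Constantin and Wu \cite{CoW} for the supercritical quasi-geostrophic equation. They interpolate with the energy to reach a Besov space whose exponent exceeds a threshold. Above the threshold, the dissipation beats the nonlinearity on each dyadic block by a power of the frequency, and the gain can be iterated. Here the required Besov bound need not be assumed. Interpolation gives the exponent $3/5$, while the two thresholds that we meet are $1/3$ and $1/2$. The first threshold makes the high frequencies of the pressure negligible. As a result, the size of $(u_1,b_1)$ off a set of measure $e^{-s}$ is controlled by its size off a set of measure $s^{-6}$. Iterating this relation, as in Ermakoff's test for series \cite{Kn}, yields an Osgood condition. We then subtract from $z_1^\pm$ the linear response to the pressure. The second threshold disposes of the high frequencies of the resulting error, and the Osgood condition controls the low ones.

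The finite Lebesgue bounds for $(u_1,b_1)$ and the $H^1$ inequality used below go back to \cite{CRW}; we include short proofs. Cutting the pressure at a frequency that is a power of the integrability parameter is an idea from \cite{CW2}. In \cite{CW2,LT}, growth rates like the one in \cite{CRW} are combined with a logarithmic Gronwall inequality. That route ties the supremum to derivatives of the solution, and we use neither it nor the rate from \cite{CRW}.

By rotation, $\p_1$ may be replaced by the derivative in any fixed direction. The equality of the two coefficients, which is also the setting of \cite{CRW}, is needed for (\ref{els}). We do not settle the case of unequal coefficients.

Section \ref{sec:2} collects the linear estimates. The theorem is stated and proved in Section \ref{sec:3}.

\section{Besov spaces and anisotropic estimates}\label{sec:2}

We write $\|\cdot\|_m$ for the norm of $L^m(\R^2)$, and $\|\cdot\|_{q,m}$ for that of $L^q(I;L^m(\R^2))$, where $I=[0,t_1]$ and $t_1\le1$. All functions in this section are real and belong to $H^\infty=\bigcap_kH^k$, continuously in time.

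Fix a smooth radial function $0\le\chi\le1$ that equals $1$ for $|\xi|\le\frac12$ and $0$ for $|\xi|\ge1$. Let $S_j$ be the Fourier multiplier $\chi(2^{-j}\xi)$, and let $\Delta_j=S_{j+1}-S_j$.

\begin{define}
For $\delta\in\R$ and $1\le m\le\infty$, set
$\|f\|_{\mathring B^\delta_{m,\infty}}=\sup_{j\in\mathbb Z}2^{\delta j}\|\Delta_jf\|_m$.
\end{define}

We use Bernstein's inequalities \cite[Chapter 2]{BCD}. If $\widehat f$ is supported in $|\xi|\le2^{j+1}$ and $r\le m$, then $\|f\|_m\le C2^{2j(1/r-1/m)}\|f\|_r$ and $\|\nabla f\|_m\le C2^j\|f\|_m$. For every $f$ one has $\|\Delta_jf\|_m\le C2^{-j}\|\Delta_j\nabla f\|_m$.

\begin{prop}\label{bes}
\begin{enumerate}
\item[1)] $\|f\|_{\mathring B^{3/5}_{3,\infty}}\le C\|\nabla f\|_{15/8}^{3/5}\,\|f\|_{30}^{2/5}$.
\item[2)] If $\widehat f$ is supported in $|\xi|\le2^{j+1}$, then for every $c\in\R$,
$$\int_\R\ \sup_{|x_2-c|\le2^{-j}}|f(x_1,x_2)|^3\,dx_1\le C2^j\|f\|_3^3 .$$
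\item[3)] If $\widehat f$ is supported in $|\xi|\le2^J$ with $J\ge1$, then $\|f\|_\infty\le C\|f\|_{30}+C\sqrt J\,\|\nabla f\|_2$.
\end{enumerate}
\end{prop}
{\it Proof}.\quad For 1), apply Bernstein's inequality to the first factor in $\|\Delta_jf\|_3\le\|\Delta_jf\|_{15/8}^{3/5}\|\Delta_jf\|_{30}^{2/5}$. In 2), the supremum is at most $\int_\R(2^j|f|^3+3f^2|\p_2f|)\,dx_2$, and $\|\p_2f\|_3\le C2^j\|f\|_3$. In 3), $\|S_0f\|_\infty\le C\|f\|_{30}$, and the integral of $|\widehat f|$ over $\frac12\le|\xi|\le2^J$ is at most $C\sqrt J\|\nabla f\|_2$. \hfill$\Box$

\vspace{.1in}
The one-dimensional inequality $\|f\|_{L^\infty}^2\le\|f\|_{L^2}\|f'\|_{L^2}$, applied in each variable, gives the standard bounds (see \cite{CW1} for the second)
\begin{align}
\|f\|_\infty^2&\le C\big(\|f\|_2\|\p_1f\|_2\|\p_2f\|_2\|\p_1\p_2f\|_2\big)^{1/2},\label{agm}\\
\int|f_1f_2f_3|\,dx&\le C\big(\|f_1\|_2\|\p_1f_1\|_2\|f_2\|_2\|\p_2f_2\|_2\big)^{1/2}\|f_3\|_2.\label{tri}
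\end{align}
The next proposition will control the pressure. Its first part is related to the form bounds in \cite{MV}.

\begin{prop}\label{pair}
\begin{enumerate}
\item[1)] $\big|\int h\,\p_1(f^2)\,dx\big|\le2\|\nabla h\|_2\|f\|_2\|\p_1f\|_2$.
\item[2)] If $\delta>\frac13$, then
$$\Big|\int(h-S_Jh)\,\p_1(f^2)\,dx\Big|\le C_\delta\,2^{-(\delta-\frac13)J}\|h\|_{\mathring B^\delta_{3,\infty}}\|f\|_2^{2/3}\|\p_1f\|_2^{4/3}.$$
\end{enumerate}
\end{prop}
{\it Proof}.\quad On a horizontal line, the integral in 1) is at most $\|h\|_{\mathring H^{1/2}(\R)}\|f^2\|_{\mathring H^{1/2}(\R)}$. Differentiating the square of the first factor in $x_2$ shows that this factor is at most $\|\nabla h\|_2$. By the double integral formula for the $\mathring H^{1/2}$ norm,
$$\|f^2\|_{\mathring H^{1/2}(\R)}\le2\|f\|_{L^\infty(\R)}\|f\|_{\mathring H^{1/2}(\R)}\le2\|f\|_{L^2(\R)}\|\p_1f\|_{L^2(\R)}.$$
Integration in $x_2$ gives 1).

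On each horizontal line, Proposition \ref{bes} bounds the $L^3(\R)$ norm of $h-S_Jh$ by $C\sum_{j\ge J}2^{j/3}\|\Delta_jh\|_3$. Also $\|f\|_{L^6(\R)}\le\|f\|_{L^2(\R)}^{2/3}\|\p_1f\|_{L^2(\R)}^{1/3}$. H\"older's inequality, first in $x_1$ and then in $x_2$, gives 2). \hfill$\Box$

\vspace{.1in}
Let $E_t=e^{t\p_1^2}$. The operator $\p_1^kE_t$ has norm at most $C_kt^{-k/2}$ on every $L^m(\R^2)$. Set
$$\T h(t)=\int_0^t\p_1E_{t-s}h(s)\,ds,\qquad\text{so that}\quad(\p_t-\p_1^2)\T h=\p_1h.$$
Maximal regularity for the one-dimensional heat equation \cite[Chapter IV]{LSU}, integrated in $x_2$, reads
\begin{equation}\label{mr}
\|\p_1\T h\|_{m,m}\le C_m\|h\|_{m,m},\qquad1<m<\infty.
\end{equation}
Part 2) below is a version of the blockwise gain of \cite{CoW} for dissipation in one direction.

\begin{prop}\label{heat}
\begin{enumerate}
\item[1)] $\|(1-E_\tau)\T h\|_{q,m}\le C\sqrt\tau\,\|h\|_{q,m}$ for $\tau>0$ and $1\le q,m\le\infty$.
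\item[2)] If $w=\T h$ and $\nabla w=\p_1G$, then
$$\|w\|_{\infty,\infty}+\sup_{j\ge0}2^{j/2}\|\Delta_jw\|_{\infty,8}\le C\big(\|h\|_{\infty,8}+\|G\|_{\infty,8}\big).$$
\end{enumerate}
\end{prop}
{\it Proof}.\quad The operator $(1-E_\tau)\p_1E_t=-\int_0^\tau\p_1^3E_{t+\sigma}\,d\sigma$ has norm at most $C\min(t^{-1/2},\tau t^{-3/2})$. The integral of this bound over $t>0$ is $C\sqrt\tau$, which proves 1).

For 2), take $\tau=2^{-j}$. Then
$$\|\Delta_jw\|_8\le C\|(1-E_\tau)\T h\|_8+C2^{-j}\|\p_1E_\tau G\|_8\le C2^{-j/2}\big(\|h\|_{\infty,8}+\|G\|_{\infty,8}\big).$$
To bound $w$ itself, sum $\|\Delta_jw\|_\infty\le C2^{j/4}\|\Delta_jw\|_8$ over $j\ge0$ and add $\|S_0w\|_\infty\le C\|h\|_{\infty,8}$. \hfill$\Box$

\vspace{.1in}
The last tool is an estimate of Krylov type \cite{Kr}. The missing vertical diffusion is compensated by the finite speed of vertical transport.

\begin{prop}\label{kry}
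Let $[t_*,t]\subset I$, $\delta>\frac12$ and $1\le A\le2^J$. Suppose that on $\R^2\times[t_*,t]$,
$$\p_tw+a\cdot\nabla w-\p_1^2w=h_1+h_2,\qquad|a|\le A,\qquad|h_2|\le\sum_{j\ge J}|\Delta_jG|.$$
Then
$$\|w(t)\|_\infty\le\|w(t_*)\|_\infty+\int_{t_*}^t\|h_1\|_\infty\,ds+C_\delta A^{\frac16}2^{-(\delta-\frac12)J}\|G\|_{L^3(I;\mathring B^\delta_{3,\infty})}.$$
\end{prop}
{\it Proof}.\quad Let $\beta$ be a real Brownian motion, and solve
$$dX_r=-a(X_r,t-r)\,dr+\sqrt2\,e_1\,d\beta_r,\qquad X_0=x.$$
By It\^o's formula,
$$w(x,t)=\mathbb E\,w(X_{t-t_*},t_*)+\mathbb E\int_0^{t-t_*}(h_1+h_2)(X_r,t-r)\,dr .$$
It therefore suffices to show that for $j\ge J$,
\begin{equation}\label{occ}
\mathbb E\int_0^{t-t_*}|\Delta_jG(X_r,t-r)|\,dr\le CA^{1/6}2^{j/2}\|\Delta_jG\|_{3,3}.
\end{equation}
Put $\tau=2^{-j}/A$, so that $A^2\tau\le1$. Given $r$, let $r_0$ be the largest multiple of $\tau$ below $r$, and condition on the past up to $r_0$.

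During $[r_0,r]$ the second coordinate of $X$ stays within $2^{-j}$ of its value $c$ at $r_0$. The first coordinate is a Brownian motion with an adapted drift bounded by $A$. By Girsanov's theorem and $A^2\tau\le1$, its law at time $r$ has a density with respect to a Gaussian measure of variance $2(r-r_0)$, and the $L^{3/2}$ norm of this density is at most $C$. H\"older's inequality and part 2) of Proposition \ref{bes} give
$$\mathbb E\,|\Delta_jG(X_r,t-r)|\le C(r-r_0)^{-1/6}2^{j/3}\|\Delta_jG(t-r)\|_3 .$$
The function $r\mapsto(r-r_0)^{-1/6}$ has norm at most $C\tau^{-1/6}$ in $L^{3/2}(0,1)$. This proves (\ref{occ}). \hfill$\Box$

\section{The main result and its proof}\label{sec:3}

\begin{thm}
Let $u_0,b_0\in H^1(\R^2)$ be divergence free. Then (\ref{mhd}) has a unique global solution with these data such that, for every $T>0$,
\begin{equation}\label{class}
(u,b)\in C([0,T];L^2)\cap L^\infty(0,T;H^1),\qquad\p_1(u,b)\in L^2(0,T;H^1).
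\end{equation}
It has the following properties.
\begin{enumerate}
\item[1)] If $u_0,b_0\in H^k$ for an integer $k\ge2$, then $(u,b)\in L^\infty(0,T;H^k)$ for every $T$. If $u_0,b_0\in H^\infty$, then $(u,b)\in C^\infty([0,\infty)\times\R^2)$.
\item[2)] If $\|(u_0,b_0)\|_2+\|(u_0,b_0)\|_\infty\le R$, then
\begin{equation}\label{sup}
\sup_{0\le t\le T}\|(u,b)(t)\|_\infty\le M,
\end{equation}
where $M$ depends only on $R$, $T$ and $\nu$.
\end{enumerate}
\end{thm}
{\it Proof}.\quad We take $\nu=1$ and work with (\ref{els}). Write
$$Z=(z^+,z^-),\quad U=(z_1^+,z_1^-),\quad V=(z_2^+,z_2^-),\quad g(t)=\|\p_1Z(t)\|_2^2 .$$
Since $\p_2V=-\p_1U$, we have $\|\nabla V\|_2^2=g$.

Assume first that $Z_0\in H^\infty$. The usual energy method \cite[Chapter 3]{MB} gives a local solution in $H^\infty$ that satisfies
\begin{equation}\label{hk}
\frac d{dt}\|Z\|_{H^k}^2\le C_k\|\nabla Z\|_\infty\|Z\|_{H^k}^2 .
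\end{equation}
It can be continued as long as $\int\|\nabla Z\|_\infty\,dt$ is finite. It also satisfies
\begin{equation}\label{en}
\|Z(t)\|_2^2+2\int_0^tg\,ds=\|Z_0\|_2^2 .
\end{equation}
The pressure is $p=(-\Delta)^{-1}\sum_{i,j}\p_i\p_j(z_i^-z_j^+)$. Expanding $-\Delta p=\sum_{i,j}\p_iz_j^-\p_jz_i^+$ and using incompressibility, we find
\begin{equation}\label{pw}
-\Delta p=\nabla\cdot W,\qquad W=z_1^+\p_1z^-+z_1^-\p_1z^+,\qquad|W|\le|U||\p_1Z|.
\end{equation}
Applying $\p_1\Delta^{-1}\,{\rm curl}$ to (\ref{els}) gives
\begin{equation}\label{veq}
(\p_t-\p_1^2)z_2^\pm=\p_1F^\pm,\qquad F^\pm=(-\Delta)^{-1}\sum_j\p_j\big(\p_1(z_j^\mp z_2^\pm)-\p_2(z_j^\mp z_1^\pm)\big).
\end{equation}

Steps 1--6 establish the following claim. {\it Suppose that the solution exists on $I=[0,t_1]$ and that}
\begin{equation}\label{hyp}
t_1\le1,\qquad\int_Ig\,dt\le\varepsilon:=\frac1{216},\qquad\|Z(0)\|_2+\|Z(0)\|_\infty\le R.
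\end{equation}
{\it Then $\|Z\|_{\infty,\infty}\le K$.} Here and below, $K$ denotes constants that depend only on $R$, and $K_m$ may also depend on $m$.

\vspace{.1in}\noindent{\bf Step 1. Finite Lebesgue norms.}
Let $2<m<\infty$. If $\p_tv+a\cdot\nabla v-\p_1^2v=\p_1h$ with $\nabla\cdot a=0$, then testing with $|v|^{m-2}v$ and using Young's inequality gives
$$\frac d{dt}\|v\|_m^2\le m\|h\|_m^2 .$$
For $v=z_1^\pm$ we have $h=-p$. With $1/r=1/m+1/2$, Sobolev's inequality and (\ref{pw}) give
$$\|p\|_m\le C_m\|W\|_r\le C_m\|U\|_m\sqrt g .$$
Hence $\|U\|_{\infty,m}\le K_m$ by Gronwall's inequality.

For $v=z_2^\pm$ we use (\ref{veq}) and the Gagliardo--Nirenberg inequality $\|V\|_{2m}^2\le C_m\|V\|_m\|\nabla V\|_2$. They give
$$\|F^\pm\|_m^2\le C_m\|Z\|_{2m}^4\le K_m+C_m\,g\,\|V\|_m^2 .$$
A second use of Gronwall's inequality bounds $V$. Thus
\begin{equation}\label{lm}
\|Z\|_{\infty,m}+\|p\|_{\infty,m}+\|F^\pm\|_{\infty,m}\le K_m,\qquad2\le m<\infty.
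\end{equation}

\noindent{\bf Step 2. High and low frequencies of the pressure.}
By (\ref{pw}), (\ref{lm}) and Proposition \ref{bes},
\begin{equation}\label{high}
\|W\|_{15/8}\le\|U\|_{30}\sqrt g\le K\sqrt g,\qquad\|p\|_{\mathring B^{3/5}_{3,\infty}}\le Kg^{3/10}.
\end{equation}
For $s>0$, let $\mu(s)$ be the smallest number $\Lambda\ge0$ such that
$$\big|\{x:\ |U(x,t)|>\Lambda\}\big|\le e^{-s}\qquad\text{for all }t\in I.$$
The function $\mu$ is nondecreasing, and $\mu(s)^2\le R^2e^s$ by (\ref{en}).

Given an integer $J\ge1$, split $W$ according to whether $|U|\le\mu(3J)$ or not. The first piece has $L^2$ norm at most $\mu(3J)\sqrt g$. The second has $L^{3/2}$ norm at most $\|U\|_{12}\,e^{-J/4}\sqrt g$. By Bernstein's inequality, $S_J$ maps $L^{3/2}$ to $L^2$ with norm at most $C2^{J/3}\le Ce^{J/4}$. Therefore
\begin{equation}\label{low}
\|\nabla S_Jp\|_2\le\|S_JW\|_2\le\big(\mu(3J)+K\big)\sqrt g .
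\end{equation}

\noindent{\bf Step 3. A recursion for $\mu$.}
Let $v$ be one of the four functions $\pm z_1^+$, $\pm z_1^-$. For $\lambda>0$ set
$$\Gamma(t)=\int(e^{\lambda v}-1-\lambda v)\,dx,\qquad f=e^{\lambda v/2}-1 .$$
The inequality $2e^{\sigma/2}\ge2+\sigma$ shows that $\|f\|_2^2\le\Gamma$. Moreover $e^{\lambda v}-1=f^2+2f$ and $\lambda^2e^{\lambda v}|\p_1v|^2=4|\p_1f|^2$. So (\ref{els}) gives
$$\Gamma'+4\|\p_1f\|_2^2\le\lambda\Big|\int p\,\p_1(f^2)\,dx\Big|+2\lambda\|p\|_2\|\p_1f\|_2 .$$
Write $p=S_Jp+(p-S_Jp)$ and apply the two parts of Proposition \ref{pair}, the second with $\delta=3/5$. By (\ref{lm}), (\ref{high}), (\ref{low}) and Young's inequality,
$$\Gamma'\le\Big[\lambda^2\big(2\mu(3J)^2+K\big)g+K\lambda^32^{-4J/5}g^{9/10}\Big]\Gamma+K\lambda^2 .$$
Initially $1+\Gamma(0)\le1+\frac12\lambda^2R^2e^{\lambda R}\le e^{2\lambda R}\le e^{1+\lambda^2R^2}$. Integrate the resulting inequality for $\log(1+\Gamma)$ and use (\ref{hyp}). Whenever $\lambda\le2^{4J/5}$, we obtain
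$$\sup_I\Gamma\le e^{1+\lambda^2B},\qquad B=2\varepsilon\mu(3J)^2+K,$$
where we may assume $B\ge1$.

Given $s\ge4$, choose $J=\lceil\log s\rceil$ and $\lambda=\sqrt{s/B}$. Then $\lambda\le\sqrt s\le2^{4J/5}$ and $3J\le6\log s$. On the set where $v>3\sqrt{sB}$, the integrand of $\Gamma$ exceeds $\frac12e^{3s}$. This set therefore has measure at most $2e^{1-2s}\le\frac14e^{-s}$. Taking the union over the four choices of $v$, we get $\mu(s)^2\le18sB$. Since $36\varepsilon=\frac16$, it follows that
\begin{equation}\label{rec}
\mu(s)^2\le\frac s6\,\mu(6\log s)^2+Ks,\qquad s\ge4 .
\end{equation}

\noindent{\bf Step 4. The Osgood condition.}
Let $\phi(s)=s+\mu(s)^2$. By (\ref{rec}) there is $s_0=s_0(R)\ge20$ such that
$$\phi(s)\le\frac s6\,\phi(6\log s)\qquad\text{for }s\ge s_0 .$$
Define $s_{n+1}=e^{s_n/6}$, so that $s_{n+1}\ge s_n+1$. The substitution $\sigma=6\log s$ gives
$$\int_{s_{n+1}}^{s_{n+2}}\frac{ds}{\phi(s)}\ge\int_{s_{n+1}}^{s_{n+2}}\frac{6\,ds}{s\,\phi(6\log s)}=\int_{s_n}^{s_{n+1}}\frac{d\sigma}{\phi(\sigma)} .$$
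The integral over $[s_0,s_1]$ is at least $(s_0+1+R^2e^{s_0+1})^{-1}$. Hence
\begin{equation}\label{osg}
\int_{s_0}^{s_n}\frac{ds}{\phi(s)}\ge\frac nK\qquad\text{for all }n\ge1 .
\end{equation}
Note that the points $s_n$ depend only on $R$.

\vspace{.1in}\noindent{\bf Step 5. The vertical components and the response to the pressure.}
The field $\tilde z=z^\pm-E_tz^\pm(0)$ is divergence free, so $\nabla\tilde z_2=\p_1(\tilde z_2,-\tilde z_1)$. By (\ref{veq}), $\tilde z_2=\T F^\pm$. Proposition \ref{heat}, (\ref{lm}) and (\ref{mr}) now give
\begin{equation}\label{vb}
\|V\|_{\infty,\infty}\le K,\qquad\|\p_1V(t)\|_{16}\le Kt^{-1/2}+\gamma(t),\quad\|\gamma\|_{L^{16}(I)}\le K .
\end{equation}
The two components of $W$ are $\p_1P$ and $Q$, where
$$P=z_1^+z_1^-,\qquad Q=z_1^+\p_1z_2^-+z_1^-\p_1z_2^+ .$$
Since $\|Q\|_8\le K\|\p_1V\|_{16}$, we obtain from (\ref{vb}) that
\begin{equation}\label{qb}
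\|Q\|_{1,8}+\sup_{t\in I}\int_0^t(t-s)^{-1/2}\|Q(s)\|_8\,ds\le K .
\end{equation}
Set $p_1=\p_1^2(-\Delta)^{-1}P$ and $\tilde p=p-p_1$. Then $-\Delta\tilde p=\p_2Q$, so $\|\nabla\tilde p\|_8\le C\|Q\|_8$. Define
$$p_2=\sum_{j\ge0}(1-E_{2^{-j}})\Delta_j\tilde p,\qquad p_3=\tilde p-p_2,\qquad\zeta_1=\T p_1,\qquad\zeta_2=\T p_2 .$$
By Bernstein's inequalities, $\|\Delta_j\tilde p\|_\infty\le C2^{-3j/4}\|Q\|_8$. Hence $\|p_2\|_\infty\le C\|Q\|_8$. As $p_3=S_0\tilde p+\sum_{j\ge0}E_{2^{-j}}\Delta_j\tilde p$, we also have
$$\|\p_1p_3\|_\infty\le C\|Q\|_8\Big(1+\sum_{j\ge0}2^{j/2}2^{-3j/4}\Big)\le C\|Q\|_8 .$$
Part 1) of Proposition \ref{heat} gives
$$\|\nabla\zeta_2\|_{1,\infty}\le C\sum_{j\ge0}2^{j/4}2^{-j/2}\|\nabla\tilde p\|_{1,8}.$$
Combining these bounds with (\ref{qb}), we get
\begin{equation}\label{z2}
\|\p_1p_3\|_{1,\infty}+\|\zeta_2\|_{\infty,\infty}+\|\nabla\zeta_2\|_{1,\infty}\le K .
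\end{equation}

For $\zeta_1$ we use the identities
$$\nabla\zeta_1=\p_1\T\big(\nabla\p_1(-\Delta)^{-1}P\big),\qquad\nabla^2\zeta_1=\p_1\T\big(\nabla^2(-\Delta)^{-1}\p_1P\big).$$
The first identity, (\ref{lm}) and part 2) of Proposition \ref{heat} show that $\zeta_1$ is bounded by $K$. From (\ref{mr}), (\ref{lm}), (\ref{high}) and (\ref{low}) we obtain
$$\|\nabla\zeta_1\|_{30,30}+\|\nabla^2\zeta_1\|_{15/8,\,15/8}\le K,\qquad\|S_J\nabla^2\zeta_1\|_{2,2}\le C\mu(3J)+K .$$
Now apply parts 1) and 3) of Proposition \ref{bes}, and H\"older's inequality in time. For every $J\ge1$,
\begin{equation}\label{z1}
\|\zeta_1\|_{\infty,\infty}+\|\nabla\zeta_1\|_{L^3(I;\mathring B^{3/5}_{3,\infty})}\le K,\qquad\|S_J\nabla\zeta_1\|_{2,\infty}\le K\sqrt{J\phi(3J)} .
\end{equation}

\noindent{\bf Step 6. The bound in $L^\infty$.}
The functions $w^\pm=z_1^\pm+\zeta_1+\zeta_2$ satisfy
$$\p_tw^\pm+z^\mp\cdot\nabla w^\pm-\p_1^2w^\pm=z^\mp\cdot\nabla(\zeta_1+\zeta_2)-\p_1p_3 .$$
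By (\ref{vb}), (\ref{z2}) and (\ref{z1}), there is $K_*=K_*(R)\ge1$ such that the continuous function
$$y(t)=K_*+\max_\pm\|w^\pm(t)\|_\infty$$
dominates $\|z^\pm(t)\|_\infty$. Also $y(0)\le K$.

Suppose that $y\le A$ on an interval $[t_*,t^*]\subset I$, and that $2^J\ge A^{12}$. Apply Proposition \ref{kry} with $\delta=3/5$ and
$$h_2=z^\mp\cdot(1-S_J)\nabla\zeta_1,\qquad G=A\nabla\zeta_1 .$$
By (\ref{z1}), the contribution of $h_2$ is at most $KA^{7/6}2^{-J/10}\le K$. So for $t\in[t_*,t^*]$,
$$y(t)\le y(t_*)+K+\int_{t_*}^ty\,\big(\|S_J\nabla\zeta_1\|_\infty+\|\nabla\zeta_2\|_\infty\big)\,ds .$$
Gronwall's inequality, (\ref{z2}) and (\ref{z1}) yield
\begin{equation}\label{gr}
\log y(t^*)\le\log y(t_*)+K+K\sqrt{(t^*-t_*)\,J\phi(3J)} .
\end{equation}

Let $T_k$ be the first time in $I$, if there is one, at which $y=2^{2^k}$. We consider only $k\ge k_0$, where $k_0=k_0(R)$ is large. If $T_{k+1}$ exists, use (\ref{gr}) on $[T_k,T_{k+1}]$ with $A=2^{2^{k+1}}$ and $J=24\cdot2^k$. On this interval $\log y$ increases by $2^k\log2$, which is at least twice the additive constant in (\ref{gr}). Since $\phi$ is increasing, we find
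$$T_{k+1}-T_k\ge\frac{2^k}{K\phi(72\cdot2^k)}\ge\frac1{72K}\int_{72\cdot2^k}^{72\cdot2^{k+1}}\frac{ds}{\phi(s)} .$$
The lengths on the left add up to at most $1$. Hence, whenever $T_k$ exists,
$$\int_{s_0}^{72\cdot2^k}\frac{ds}{\phi(s)}\le K .$$
By (\ref{osg}), this bounds $k$ in terms of $R$. Therefore $y\le K$ on $I$, and the claim is proved.

By (\ref{en}), any interval $[0,T]$ inside the lifespan can be divided into at most $1+T+108\|Z_0\|_2^2$ intervals on which the first two conditions in (\ref{hyp}) hold. Applying the claim on each of them in turn proves (\ref{sup}) for $H^\infty$ solutions, throughout their lifespan.

\vspace{.1in}\noindent{\bf Step 7. Smooth solutions are global.}
For $n=1,2$, let $Y_n=\|\nabla^nZ\|_2^2$ and $D_n=\|\p_1\nabla^nZ\|_2^2$. We have
$$\tfrac12Y_1'+D_1=-\sum_{\pm,i,j,k}\int\p_kz_j^\mp\,\p_jz_i^\pm\,\p_kz_i^\pm\,dx .$$
Recall that the entries of $\nabla V$ are, up to sign, entries of $\p_1Z$. If $k=1$ or $i=2$, two of the three factors are of this kind. The term is then at most $Y_1^{1/2}\|\p_1Z\|_4^2\le C(gY_1D_1)^{1/2}$. The remaining integrals add up to
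$$\sum_\pm\int\big(\p_1z_1^\pm\,\p_2z_1^\mp-\p_1z_1^\mp\,\p_2z_1^\pm\big)\,\p_2z_1^\pm\,dx .$$
After an integration by parts in $x_1$, this is at most $C\|U\|_\infty(Y_1D_1)^{1/2}$ in absolute value. Thus
\begin{equation}\label{h1}
Y_1'+D_1\le C\big(g+\|U\|_\infty^2\big)Y_1 .
\end{equation}

At the next order, the nonlinear terms have the form
$$\int\p_k\p_lz_j^\mp\,\p_jz_i^\pm\,\p_k\p_lz_i^\pm\,dx\qquad\text{or}\qquad\int\p_kz_j^\mp\,\p_j\p_lz_i^\pm\,\p_k\p_lz_i^\pm\,dx .$$
Whether $j=1$ or $j=2$, one of the first two factors is an entry of $\p_1Z$ or of $\p_1\nabla Z$. By (\ref{tri}), each term is therefore at most
$$C\int\big(|\nabla^2Z||\p_1Z|+|\nabla Z||\p_1\nabla Z|\big)|\nabla^2Z|\,dx\le C(Y_1D_1)^{1/4}Y_2^{3/4}D_2^{1/4}.$$
Young's inequality gives
\begin{equation}\label{h2}
Y_2'+D_2\le C(Y_1D_1)^{1/3}Y_2 .
\end{equation}

By (\ref{sup}), (\ref{h1}) and (\ref{h2}), on any bounded part of the lifespan $Y_1$ and $Y_2$ are bounded and $D_1$ and $D_2$ are integrable. Then (\ref{agm}), applied to $\nabla Z$, shows that $\|\nabla Z\|_\infty$ is integrable. So the solution is global. By (\ref{hk}), for $k\ge2$ its $H^k$ norm on $[0,T]$ is bounded in terms of $T$ and $\|Z_0\|_{H^k}$. Smoothness in time follows from the equation.

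\vspace{.1in}\noindent{\bf Step 8. Data in $H^1$.}
For a smooth solution, (\ref{agm}) and (\ref{en}) give $\|Z\|_\infty^2\le C\|Z_0\|_2^{1/2}Y_1^{1/2}D_1^{1/4}$. Inserting this and $g\le Y_1$ in (\ref{h1}), we obtain
$$Y_1'+\tfrac12D_1\le C\big(1+\|Z_0\|_2^{2/3}\big)Y_1^2 .$$
So there is an initial time interval on which $\sup Y_1$, $\int D_1\,dt$ and $\int\|Z\|_\infty^2\,dt$ are bounded. Its length and the bounds depend only on $\|Z_0\|_{H^1}$. At some time in this interval, $\|Z\|_\infty$ is bounded in terms of $\|Z_0\|_{H^1}$. Using (\ref{sup}) and (\ref{h1}) from that time on, we conclude that the norms in (\ref{class}) are bounded in terms of $T$ and $\|Z_0\|_{H^1}$.

Next, let $Z$ and $\bar Z$ be two solutions in the class (\ref{class}), and let $\theta=Z-\bar Z$. By (\ref{agm}), both solutions lie in $L^2_tL^\infty_x$, so their time derivatives lie in $L^2_tL^2_x$. This justifies the identity
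$$\frac12\frac d{dt}\|\theta\|_2^2+\|\p_1\theta\|_2^2=-\sum_\pm\int\big(\theta_1^\mp\,\p_1\bar z^\pm+\theta_2^\mp\,\p_2\bar z^\pm\big)\cdot\theta^\pm\,dx .$$
Apply (\ref{tri}) to the first term with $(f_1,f_2)=(\theta_1^\mp,\p_1\bar z^\pm)$. Apply it to the second with $(f_1,f_2)=(\p_2\bar z^\pm,\theta_2^\mp)$, using $\p_2\theta_2^\mp=-\p_1\theta_1^\mp$. After Young's inequality,
\begin{equation}\label{uq}
\frac d{dt}\|\theta\|_2^2\le C\big(\|\nabla\bar Z\|_2\|\p_1\nabla\bar Z\|_2\big)^{2/3}\|\theta\|_2^2 .
\end{equation}
This proves uniqueness.

Finally, given $Z_0\in H^1$, consider the global smooth solutions with data $S_nZ_0$. They are uniformly bounded in the class (\ref{class}), and by (\ref{uq}) they form a Cauchy sequence in $C([0,T];L^2)$. Their limit is the required solution. The operators $S_n$ are uniformly bounded on $H^k$ and on $L^\infty$, so the estimates in 1) and 2) pass to the limit. \hfill$\Box$

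\end{document}
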